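\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label={(\roman*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
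\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\av}{av}

\title{Foliated Yang--Mills theory and the\\ Hitchin--Kobayashi correspondence along the leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper concerns the existence of solutions in foliated Yang--Mills theory. Its main result is a Hitchin--Kobayashi correspondence along the leaves of an arbitrary compact foliated manifold with K\"ahler leaves.

\medskip
\noindent\textit{Foliated Yang--Mills theory.} In \cite[\S5.2]{Gr}, Grad extends Yang--Mills theory from principal bundles to regular Lie algebroids $A\Rightarrow M$. The fields are the splittings $\sigma$ of the sequence $0\to\mathfrak k\to A\to T\F\to0$, the action is the squared $L^2$-norm of the curvature $F^\sigma$, and its critical points are the solutions of
\begin{equation}\label{eq:ym}\tag{YM}
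\mathrm d^{\nabla^\sigma}\star_\F F^\sigma=0.
\end{equation}
The theory is set up there for foliations by the fibres of a submersion. Outside of special examples, it is left open when solutions exist and what the infimum of the action is.

The equation makes sense for any foliation with oriented Riemannian leaves. Its basic non-abelian instance comes from a Hermitian vector bundle $E$. Let $A$ consist of the unitary derivations of $E$ with symbol in $T\F$, modulo scalars, so that $\mathfrak k=\mathfrak{su}(E)$. Suppose the leaves are K\"ahler and $E$ is holomorphic along them. Every Hermitian metric $h$ on $E$ has a leafwise Chern connection, which becomes a splitting of $A$ once we identify $h$ with the given metric. By the K\"ahler identities, this splitting solves \eqref{eq:ym} whenever $h$ is \emph{projectively Hermitian--Einstein}, that is, whenever the trace-free part $K_h^\circ$ of its mean curvature $K_h=i\Lambda F_h$ vanishes.

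\medskip
\noindent\textit{Stability.} When $M$ consists of a single leaf, the theorems of Narasimhan--Seshadri \cite{NS}, Donaldson \cite{Do85} and Uhlenbeck--Yau \cite{UY} say that irreducible solutions correspond to stable bundles. Following Atiyah and Bott \cite{AB}, the infimum of the action is read off from the Harder--Narasimhan filtration. Our question is whether these results hold along the leaves of a general foliation. The leaves may now have infinite volume, and there may be no invariant transverse measure. The equation is elliptic only along the leaves, so Rellich's theorem, on which the classical proofs depend, fails on $M$.

We obtain a positive answer with no assumption on the dynamics of $\F$. The degree is measured by one of Garnett's \emph{harmonic measures} $m$, which exist for every compact foliation, and the subobjects are coherent subsheaves on the leaves which vary measurably. We now summarize the results section by section.

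\subsection*{Sections \ref{sec:background} and \ref{sec:perturbed}: The perturbed equation}
After defining degree and stability, we solve the Uhlenbeck--Yau perturbation of the Hermitian--Einstein equation on $M$. We show that the mean curvatures of its solutions form a Cauchy family in $L^2(m)$. This follows from the nonpositive curvature of the space of metrics, and it replaces compactness.

\subsection*{Section \ref{sec:hn}: Harder--Narasimhan filtrations}
The limit determines the infimum of the action on a complex gauge orbit.
\begin{thm}
For every ergodic harmonic measure $m$, the bundle $E$ has a measurable Harder--Narasimhan filtration. Its slopes $\mu_1(m)\ge\dots\ge\mu_r(m)$ satisfy
\[
\inf_h\int_M|K_h|^2\,dm=\sum_a\mu_a(m)^2,\qquad\qquad \inf_h\max_M\lambda_{\max}(K_h)=\max_m\mu_1(m),
\]
where $h$ ranges over the smooth metrics. Moreover, $K_h^\circ$ can be made uniformly small if and only if $E$ is semistable for every ergodic harmonic measure.
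\end{thm}

\subsection*{Section \ref{sec:hk}: The Hitchin--Kobayashi correspondence}
The central result produces exact solutions of \eqref{eq:ym}.
\begin{thm}
Let $m$ be an ergodic harmonic measure. Then $E$ is $m$-stable if and only if it admits an irreducible, tame, projectively Hermitian--Einstein metric. This metric is measurable, smooth on almost every leaf, and unique up to a conformal factor.
\end{thm}
\noindent Tameness is a growth condition which all bounded metrics satisfy. For a single leaf, this is the Donaldson--Uhlenbeck--Yau theorem. For leaves of real dimension two, the solutions are projectively flat, and we obtain a Narasimhan--Seshadri theorem for foliations.

We do not show that approximate solutions converge. Instead, we record their distribution by a probability measure in each fibre. If this measure concentrates on subspaces, they form destabilizing subsheaves. If it does not, it has a barycentre, and the barycentre is the solution.

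\subsection*{Section \ref{sec:examples}: Examples}
The solutions of Theorem 2 are only measurable across the leaves, and the trace of $K_h$ is not prescribed. We show that neither restriction can be removed, and we exhibit an infinite-dimensional family of stable holomorphic structures. The paper ends with a discussion of related work.

\section{Background}\label{sec:background}

\subsection{Foliations with K\"ahler leaves}
Let $M$ be a closed manifold and $\F$ a smooth foliation. We assume $\F$ has a finite atlas of charts $B\times T$, with $B\subset\mathbb C^n$ a ball, whose transition maps are holomorphic along the plaques. Each chart is taken relatively compact in a larger one. We fix a smooth leafwise K\"ahler form $\omega$ and put $\Delta=i\Lambda\partial\db$, which is half the leafwise Laplacian. We also fix a smooth complex vector bundle $E\to M$ of rank $r$, with transition functions holomorphic along the plaques. If the leaves are oriented surfaces, then any leafwise metric, together with any leafwise connection on a complex vector bundle, defines such data.

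All derivatives are taken along the leaves. A function or a metric is \emph{regular} if its leafwise derivatives of all orders exist and are continuous on $M$. By mollification, regular objects are limits of smooth ones in the leafwise $C^2$-topology.

Fix a smooth Hermitian metric $h_0$ on $E$ and write $K_0=K_{h_0}$. A metric is \emph{normalized} if it induces the same metric on $\det E$ as $h_0$. Every metric is conformal to a normalized one, and conformal changes do not affect $K^\circ$. For normalized metrics, $K_h-K_k=K_h^\circ-K_k^\circ$.

Given two metrics, $h^{-1}k$ denotes the endomorphism with $k(\cdot,\cdot)=h(h^{-1}k\,\cdot,\cdot)$. The inner products on a fibre form a symmetric space of nonpositive curvature, with distance $d(h,k)=|\log h^{-1}k|$. Its exponential map does not decrease distances, that is,
\begin{equation}\label{eq:npc}
d(k,k')\ge|\log h^{-1}k-\log h^{-1}k'|_h .
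\end{equation}
We will constantly use the quantities
\[
u(k,h)=\log\tr(h^{-1}k),\qquad q(k,h)=\frac{h^{-1}k}{\tr(h^{-1}k)},\qquad Q(k,h)=|q^{-1/2}\db q|^2_k .
\]
The endomorphism $q=q(k,h)$ is positive, has trace one, and is self-adjoint for both metrics. In particular, $|\nabla^kq|^2=2|\db q|^2\le2Q(k,h)$. The following identities are standard \cite{UY,Si}.

\begin{lemma}
Let $s=\log h^{-1}k$ have eigenvalues $\lambda_a$, and put $\theta(t)=(e^t-1)/t$. With matrix entries taken in an $h$-unitary eigenbasis of $s$,
\begin{align}
\tfrac12\Delta|s|^2&=\tr\big(s(K_h-K_k)\big)+\textstyle\sum_{a,b}\theta(\lambda_a-\lambda_b)\,|(\db s)_{ab}|^2,\label{eq:ids}\\
\Delta u(k,h)&=\tr\big(q(K_h-K_k)\big)+Q(k,h).\label{eq:idu}
\end{align}
\end{lemma}
\begin{proof}
Put $G=e^s$, so that $K_k-K_h=i\Lambda\db(G^{-1}\partial_hG)$. For a smooth function $\Phi$ on $\R$ we have $\partial\tr\Phi(s)=\tr(\Phi'(s)G^{-1}\partial_hG)$. Applying $i\Lambda\db$ gives
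\[
\Delta\tr\Phi(s)=\tr\big(\Phi'(s)(K_h-K_k)\big)+i\Lambda\tr\big(G^{-1}\partial_hG\wedge\db\Phi'(s)\big).
\]
For $\Phi(t)=t^2/2$, use $(G^{-1}\partial_hG)_{ba}=\theta(\lambda_a-\lambda_b)(\partial_hs)_{ba}$. For $\Phi=\exp$, use $G^{-1}\partial_hG=(\partial_kG)G^{-1}$, which turns the last term into $|G^{-1/2}\db G|_k^2$. It remains to note that $Q=|G^{-1/2}\db G|_k^2/\tr G-|\db\tr G|^2/(\tr G)^2$.
\end{proof}

We will quote three results about a holomorphic vector bundle with a smooth metric $h_0$ over a K\"ahler manifold.
\begin{itemize}
\item[(D)] \emph{Dirichlet problem.} On a compact connected domain with nonempty smooth boundary, and for any $\eps\ge0$, there is a smooth metric $h$ with $K_h+\eps\log h_0^{-1}h=0$ which equals $h_0$ on the boundary. See \cite{Do92} for $\eps=0$ and \cite[Theorem 5.1]{ZZZ} in general.
\item[(R)] \emph{Interior estimates.} Bounds on $d(h_0,h)$ and $|K_h|$ over a ball imply interior $C^{1,\alpha}$-bounds on $h$; see \cite[Proposition 1]{BS} and \cite[Theorem C.1]{JW}. By Schauder theory, bounded solutions of the equations in this paper satisfy interior bounds on all derivatives. These bounds are uniform over the plaques, since $M$ is compact.
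\item[(W)] \emph{Weakly holomorphic subbundles.} An orthogonal projection $\pi\in W^{1,2}_\loc$ with $(1-\pi)\db\pi=0$ is almost everywhere the projection onto a saturated coherent subsheaf \cite{UY,Po}. This statement is local.
\end{itemize}

\subsection{Harmonic measures}
A Borel probability measure $m$ on $M$ is \emph{harmonic} if $\int\Delta f\,dm=0$ for all smooth, hence all regular, functions $f$. We use the following facts from \cite{Ga}; see also \cite{Ca}. Harmonic measures exist. In a chart, they have the form
\[
dm=\rho(z,t)\,d\vol_t(z)\,d\tau(t),
\]
with $\rho(\cdot,t)$ positive and harmonic. After normalizing $\rho(0,t)=1$, Harnack's inequality bounds $\rho$, $\rho^{-1}$ and $\nabla\rho$. The saturation of a $\tau$-null set is null, so we can speak of almost every leaf. Finally, every harmonic measure is an integral of \emph{ergodic} ones, for which measurable functions that are constant along the leaves are constant almost everywhere. Measurability always refers to the completion of $m$.

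We fix a partition of unity $(\chi_i)$ subordinate to the atlas. The next lemma takes the place of Stokes' theorem.

\begin{lemma}\label{lem:stokes}
Let $f,g$ be measurable functions, locally integrable on almost every leaf, with $\Delta f\ge g$ there in the sense of distributions. If $f$ is bounded above and the negative part of $g$ is $m$-integrable, then $\int g\,dm\le0$.
\end{lemma}
\begin{proof}
The finite signed measure $\sum_i\Delta(\chi_i\rho_i)\,d\vol\,d\tau_i$ annihilates smooth functions, so it is zero. By Kato's inequality, the bounded function $\max(f,-j)$ has Laplacian at least $1_{\{f>-j\}}g$. Testing against $\chi_i\rho_i$ on the plaques, integrating in $\tau_i$ and summing over $i$ gives $\int_{\{f>-j\}}g\,dm\le0$. Now let $j\to\infty$.
\end{proof}

\subsection{Degree and stability}
Let $m$ be ergodic. A finite set of subsheaves on each leaf cannot in general be ordered measurably, so we allow unordered sets as test objects.

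\begin{definition}
A \emph{system} $\V$ assigns to almost every leaf $L$ a finite nonempty set $\{V_1,\dots,V_l\}$ of nonzero saturated coherent subsheaves of $E|_L$. We require that their fibres are linearly independent almost everywhere, and that $x\mapsto\{V_1(x),\dots,V_l(x)\}$ is measurable. A system with $l=1$ is a \emph{measurable subsheaf}, and $\{E\}$ is the \emph{trivial} system.
\end{definition}

The rank $\sum_a\rank V_a$ of a system is constant by ergodicity. Given a metric $h$, let $\pi_a$ be the $h$-orthogonal projection onto $V_a$, and let $\sigma_a$ be a local generator of $\det V_a\subset\Lambda^{\rank V_a}E$. As $\sigma_a$ vanishes only in codimension at least two, the Chern--Weil formula holds in the sense of distributions:
\begin{equation}\label{eq:cw}
c_h(\V):=\textstyle\sum_a\big(\tr(\pi_aK_h)-|\db\pi_a|_h^2\big)=-\Delta\sum_a\log|\sigma_a|^2_h .
\end{equation}
For regular $h$, we define
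\[
\deg\V=\int_Mc_h(\V)\,dm\in[-\infty,\infty),\qquad\mu(\V)=\deg\V/\rank\V .
\]
The degree does not depend on $h$. Indeed, if $k$ is another regular metric, then $c_k(\V)-c_h(\V)$ is the Laplacian of the bounded function $\sum_a\log(|\sigma_a|_h^2/|\sigma_a|_k^2)$. If the degree for $k$ is finite, Lemma \ref{lem:stokes} shows that it is at most the degree for $h$, and we can then exchange the two metrics.

\begin{definition}
The bundle $E$ is \emph{$m$-semistable} if $\mu(V)\le\mu(E)$ for all measurable subsheaves $V$. It is \emph{$m$-stable} if $\mu(\V)<\mu(E)$ for all nontrivial systems $\V$.
\end{definition}
\noindent If $m$ is carried by a compact leaf, these are the usual notions of slope stability on that leaf.

\section{The perturbed equation}\label{sec:perturbed}

For $\eps>0$, consider the equation of Uhlenbeck and Yau,
\begin{equation}\label{eq:pert}
K_h+\eps\log h_0^{-1}h=0 .
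\end{equation}

\begin{theorem}\label{thm:pert}
Equation \eqref{eq:pert} has a unique regular solution $h^\eps$. Its mean curvature $\kappa_\eps$ is $h_0$-self-adjoint and satisfies $|\kappa_\eps|\le\max|K_0|$. For every harmonic measure $m$, the family $\kappa_\eps$ converges in $L^2(m)$ as $\eps\to0$.
\end{theorem}

Both uniqueness and convergence come from the following comparison.

\begin{lemma}\label{lem:comparison}
Suppose $h$ and $k$ solve \eqref{eq:pert} on a plaque, with parameters $\eps$ and $\delta$. Then
\[
\Delta d(h,k)^2\ge(\eps+\delta)\,d(h,k)^2+(\eps-\delta)\big(d(h_0,h)^2-d(h_0,k)^2\big).
\]
\end{lemma}
\begin{proof}
Let $s=\log h^{-1}k$. We have $K_h=\eps\log h^{-1}h_0$, and \eqref{eq:npc} gives $d(h_0,k)\ge|s-\log h^{-1}h_0|_h$. Squaring, we get
\[
2\tr(sK_h)\ge\eps\big(d(h,k)^2+d(h_0,h)^2-d(h_0,k)^2\big).
\]
Exchanging the metrics gives the analogous bound for $-2\tr(sK_k)$. Add the two and use \eqref{eq:ids}.
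\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
Assume first that no leaf is compact. Exhaust a leaf by compact domains and solve \eqref{eq:pert} on each of them by (D). For $s=\log h_0^{-1}h$, equation \eqref{eq:ids} gives $\frac12\Delta|s|^2\ge\eps|s|^2-|K_0||s|$, so $\eps|s|\le\max|K_0|$ by the maximum principle. By (R), a subsequence converges to a solution on the leaf with the same bound. Choosing one on each leaf, we get a bounded solution $h$ on $M$, with uniformly bounded leafwise derivatives. So far it has no transverse regularity.

Let $h'$ be any bounded solution, possibly equal to $h$. The closure $Z$ of the union of the two graphs is a compact subset of the bundle of inner products. Let $D$ be the largest distance between two points of $Z$ in the same fibre, and suppose it is attained by $p,p'$ over $x$. By (R), we can take limits of $h$ or $h'$ along nearby plaques. This gives solutions $k,k'$ on the plaque through $x$, with graphs in $Z$, such that $k(x)=p$ and $k'(x)=p'$. The function $d(k,k')^2$ has a maximum at $x$, so Lemma \ref{lem:comparison} gives $0\ge2\eps D^2$. Hence $Z$ is a graph, which means that $h=h'$ is continuous. It is regular because of the uniform bounds on its derivatives.

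If some leaf is compact, apply this to the product of $M$ with a $3$-torus foliated by dense parallel planes. By uniqueness, the solution is invariant under the translations of the torus, so it descends to $M$.

For the convergence, integrate Lemma \ref{lem:comparison} against $m$. By \eqref{eq:npc} we have $d(h^\eps,h^\delta)\ge|\kappa_\eps/\eps-\kappa_\delta/\delta|$, while $d(h_0,h^\eps)=|\kappa_\eps|/\eps$. With norms in $L^2(m)$, we obtain
\[
\delta\|\kappa_\eps\|^2+\eps\|\kappa_\delta\|^2\le(\eps+\delta)\langle\kappa_\eps,\kappa_\delta\rangle,
\]
or equivalently,
\[
(\eps+\delta)\|\kappa_\eps-\kappa_\delta\|^2\le(\eps-\delta)\big(\|\kappa_\eps\|^2-\|\kappa_\delta\|^2\big).
\]
For $\delta<\eps$ this gives $\|\kappa_\eps-\kappa_\delta\|^2\le\|\kappa_\eps\|^2-\|\kappa_\delta\|^2$. Thus $\|\kappa_\eps\|$ decreases as $\eps\to0$, and $\kappa_\eps$ is Cauchy. This last step is the Hilbert space argument of Crandall and Pazy \cite{CP}.
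\end{proof}

\section{Harder--Narasimhan filtrations}\label{sec:hn}

\subsection{The filtration of an ergodic measure}
We write $\lambda_1(K)\ge\dots\ge\lambda_r(K)$ for the eigenvalues of a mean curvature $K$.

\begin{theorem}\label{thm:hn}
Let $m$ be an ergodic harmonic measure. There are constants $\mu_1\ge\dots\ge\mu_r$ with the following properties.
\begin{enumerate}
\item $\lambda_a(\kappa_\eps)\to\mu_a$ in $L^2(m)$ as $\eps\to0$.
\item Every measurable subsheaf of rank $p$ has degree at most $\mu_1+\dots+\mu_p$. Equality holds for the members of a filtration $E_1\subset\dots\subset E_l=E$ by measurable subsheaves, whose ranks are $r$ and the indices $p$ with $\mu_p>\mu_{p+1}$.
\item $\inf_h\int|K_h|^2dm=\sum_a\mu_a^2$, where $h$ ranges over the smooth metrics.
\end{enumerate}
\end{theorem}
\noindent By (ii), the \emph{slopes} $\mu_a=\mu_a(m)$ do not depend on $h_0$, and $E$ is $m$-semistable if and only if $\mu_1=\mu_r$. Given the strong convergence of Theorem \ref{thm:pert}, the proof follows the pattern of \cite[\S5]{Si} and \cite{LZZ}.

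\begin{proof}
Let $\kappa=\lim\kappa_\eps$ and $W_\eps(t)=\int_0^{1/\eps}e^{-ty}dy$. Apply \eqref{eq:ids} to $h_0$ and $h^\eps$, multiply by $\eps$ and integrate. In an eigenbasis of $\kappa_\eps$, with eigenvalues $\lambda_a$, we get
\begin{equation}\label{eq:energy}
\int\sum_{a,b}W_\eps(\lambda_a-\lambda_b)|(\db\kappa_\eps)_{ab}|^2\,dm=\int\tr(\kappa_\eps K_0)\,dm-\|\kappa_\eps\|^2 .
\end{equation}
As $\eps$ decreases to $0$, $W_\eps(t)$ increases to $1/t$ for $t>0$, and to $\infty$ for $t\le0$. Since $\kappa_\eps$ is uniformly bounded, $\db\kappa_\eps$ is bounded in $L^2(m)$. Hence $\kappa$ is $W^{1,2}_\loc$ on almost every leaf, and $\db\kappa_\eps$ converges weakly to $\db\kappa$.

Fix $\delta>0$ and bound $W_\eps$ from below by $W_\delta$. Multiplication of the entries by $W_\delta(\lambda_a-\lambda_b)^{1/2}$ is an operator depending continuously on $\kappa_\eps$, so it converges boundedly in measure. We can therefore pass to the limit by weak lower semicontinuity, and then let $\delta\to0$. In an eigenbasis of $\kappa$, we find that $(\db\kappa)_{ab}=0$ whenever $\lambda_a\le\lambda_b$, and that
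\begin{equation}\label{eq:limit}
\int\sum_{\lambda_a>\lambda_b}\frac{|(\db\kappa)_{ab}|^2}{\lambda_a-\lambda_b}\,dm\le\int\tr(\kappa K_0)\,dm-\|\kappa\|^2 .
\end{equation}
In particular, the real functions $\tr\kappa^p$ satisfy $\db\tr\kappa^p=0$. By ergodicity, the eigenvalues of $\kappa$ are constants $\mu_a$, which proves (i).

Let $\beta_1>\dots>\beta_l$ be the distinct eigenvalues, and let $\pi_i$ be the spectral projection for the eigenvalues $\ge\beta_i$. It is a polynomial in $\kappa$. We have $(\db\pi_i)_{ab}=(\db\kappa)_{ab}/(\lambda_a-\lambda_b)$ if $\lambda_a\ge\beta_i>\lambda_b$, and all other entries vanish. So $(1-\pi_i)\db\pi_i=0$, and by (W) the image of $\pi_i$ is a measurable subsheaf $E_i$. Since $\kappa=\beta_l\,\id+\sum_{i<l}(\beta_i-\beta_{i+1})\pi_i$, the inequality \eqref{eq:limit} reads
\begin{equation}\label{eq:weighted}
\beta_l\deg E+\sum_{i<l}(\beta_i-\beta_{i+1})\deg E_i\ \ge\ \sum_a\mu_a^2=\beta_ld_l+\sum_{i<l}(\beta_i-\beta_{i+1})d_i,
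\end{equation}
where $d_i=\mu_1+\dots+\mu_{\rank E_i}$. On the other hand, for a measurable subsheaf $V$ of rank $p$ and any regular metric $h$, equation \eqref{eq:cw} gives
\begin{equation}\label{eq:kyfan}
\deg V\le\int\big(\lambda_1(K_h)+\dots+\lambda_p(K_h)\big)\,dm,
\end{equation}
with equality for $V=E$. Taking $h=h^\eps$ and $\eps\to0$ proves the bound in (ii), as well as $\deg E=d_l$. Now \eqref{eq:weighted} forces $\deg E_i=d_i$ for all $i$.

For (iii), apply \eqref{eq:kyfan} to the sheaves $E_i$. It shows that the decreasing vector $(\int\lambda_a(K_h)\,dm)_a$ majorizes $(\mu_a)_a$. By convexity, $\int|K_h|^2dm\ge\sum_a\mu_a^2$. By (i), smooth approximations of $h^\eps$ come arbitrarily close to this bound.
\end{proof}

\begin{corollary}[Infimum of the action]\label{cor:ab}
If $n=1$, then $\inf_h\int|F_h|^2dm=\sum_a\mu_a^2$. If $n\ge2$ and $m$ is the product of the leafwise volume with an invariant transverse measure, whose foliation cycle is $S$, then
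\[
\inf_h\int_M|F_h|^2dm=\sum_a\mu_a^2-\frac{8\pi^2}{(n-2)!}\big\langle \mathrm{ch}_2(E)\,\omega^{n-2},S\big\rangle .
\]
In the latter case, an $m$-semistable bundle satisfies $\big\langle(2rc_2-(r-1)c_1^2)\,\omega^{n-2},S\big\rangle\ge0$.
\end{corollary}
\begin{proof}
For $n=1$ we have $|F_h|=|K_h|$. For $n\ge2$, use the identity
\[
(|K_h|^2-|F_h|^2)\,\frac{\omega^n}{n!}=\tr(iF_h\wedge iF_h)\wedge\frac{\omega^{n-2}}{(n-2)!}
\]
and the fact that $S$ is closed. For the last claim, apply the same identity to the trace-free part of $F_{h^\eps}$ and let $\eps\to0$.
\end{proof}

\subsection{Uniform estimates}
The metrics $h^\eps$ do not depend on $m$. This allows us to pass from averages to uniform bounds.

\begin{theorem}\label{thm:minimax}
With $h$ ranging over the smooth metrics and $m$ over the ergodic harmonic measures,
\[
\lim_{\eps\to0}\max_M\lambda_1(\kappa_\eps)=\inf_h\max_M\lambda_1(K_h)=\max_m\mu_1(m).
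\]
\end{theorem}

\begin{lemma}\label{lem:convex}
Let $\alpha=\limsup_{\eps\to0}\max_M\lambda_1(\kappa_\eps)$. Every convex combination $f=\sum_it_i\lambda_1(K_{k_i})$, with regular metrics $k_i$, satisfies $\max_Mf\ge\alpha$.
\end{lemma}
\begin{proof}
Let $k$ be one of the $k_i$, and put $w=u(k,h^\eps)$ and $q=q(k,h^\eps)$. In an $h_0$-unitary eigenbasis $(e_a)$ of $\kappa_\eps$, with eigenvalues $\lambda_a$, the diagonal entries of $q$ are
\[
p_a=e^{\lambda_a/\eps-w}\,k(e_a,e_a),\qquad\textstyle\sum_ap_a=1 .
\]
The numbers $\log k(e_a,e_a)$ are bounded and $\sum_ap_a\log p_a\ge-\log r$. Hence, with $C$ independent of $\eps$,
\[
|\eps w-\lambda_1(\kappa_\eps)|\le C\eps,\qquad\tr(q\kappa_\eps)=\textstyle\sum_ap_a\lambda_a\ge\eps w-C\eps .
\]
Now \eqref{eq:idu} gives $\Delta w\ge\eps w-C\eps-\lambda_1(K_k)$. Take the convex combination of these inequalities, and evaluate it at a maximum of $\sum_it_iu(k_i,h^\eps)$. We obtain $\max\lambda_1(\kappa_\eps)\le\max f+2C\eps$.
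\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
By the lemma, the convex hull of the functions $\lambda_1(K_k)$ is disjoint from the open convex set $\{f\in C(M)\mid\max f<\alpha\}$. The Hahn--Banach theorem gives a probability measure $m'$ with $\int\lambda_1(K_k)\,dm'\ge\alpha$ for all regular $k$. Replacing $k$ by $e^{tf}k$ subtracts $t\Delta f$ from the integrand. As $t\in\R$ is arbitrary, $m'$ is harmonic.

Decompose $m'$ into ergodic measures, take $k=h^\eps$, and let $\eps\to0$. By Theorem \ref{thm:hn}(i) and dominated convergence, some ergodic component $m$ has $\mu_1(m)\ge\alpha$. On the other hand, \eqref{eq:kyfan} for $V=E_1$ shows that $\mu_1(m)\le\max\lambda_1(K_h)$ for every ergodic $m$ and every regular $h$, in particular for $h=h^\eps$. The theorem follows.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item $E$ has smooth metrics with $\max|K_h^\circ|$ arbitrarily small if and only if it is $m$-semistable for every ergodic harmonic measure $m$.
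\item $E$ has a smooth metric with $K_h>0$ if and only if $\mu_r(m)>0$ for all such $m$.
\end{enumerate}
\end{corollary}
\begin{proof}
The metrics induced by $h^\eps$ on $E^*$ and on $\End E$ solve \eqref{eq:pert} for the induced background metrics. By Theorem \ref{thm:hn}(i), the slopes of these bundles are therefore $-\mu_a$ and $\mu_a-\mu_b$. Apply Theorem \ref{thm:minimax} to $\End E$ for (i), and to $E^*$ for (ii).
\end{proof}

\section{The Hitchin--Kobayashi correspondence}\label{sec:hk}

Throughout this section, $m$ is an ergodic harmonic measure and $r\ge2$; for line bundles there is nothing to prove.

\begin{definition}
A \emph{solution} is a measurable normalized metric $k$, defined and smooth on almost every leaf, with $K_k^\circ=0$. Put $u_k=u(k,h_0)\ge0$. By \eqref{eq:idu}, the function $\Delta u_k$ is bounded below, and we call $k$ \emph{tame} if
\[
\int_M\Delta u_k\,dm\le0 .
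\]
A system is \emph{parallel} if its members are preserved by the Chern connection of $k$, that is, if $\db\pi_a=0$ for the $k$-orthogonal projections. The solution is \emph{irreducible} if the only parallel system is the trivial one.
\end{definition}

\begin{remark}
By Lemma \ref{lem:stokes}, bounded solutions are tame. Changing $h_0$ and renormalizing $k$ alters $u_k$ by a bounded function, so the same lemma shows that tameness does not depend on $h_0$.
\end{remark}

\begin{theorem}\label{thm:hk}
The bundle $E$ is $m$-stable if and only if it admits an irreducible tame solution. In that case, it has exactly one tame solution.
\end{theorem}

We first prove the easier implication and uniqueness. The rest of the section is devoted to existence.

\subsection{From solutions to stability}
\begin{proposition}\label{prop:easy}
Let $k$ be a tame solution. Every system satisfies $\mu(\V)\le\mu(E)$, with equality if and only if it is parallel. If $k$ is irreducible, it is the only tame solution.
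\end{proposition}
\begin{proof}
Let $p=\rank\V$ and $f=\sum_a\log(|\sigma_a|_k^2/|\sigma_a|_{h_0}^2)$. Since $k$ is normalized, we have $-p(r-1)u_k\le f\le pu_k$ and $K_k=\frac1r(\tr K_0)\,\id$. By \eqref{eq:cw},
\[
\Delta f=c_{h_0}(\V)-\tfrac pr\tr K_0+\textstyle\sum_a|\db\pi_a|_k^2 .
\]
If $\deg\V$ is finite, Lemma \ref{lem:stokes} applied to $f-pu_k$ gives
\[
\deg\V-p\mu(E)+\int\textstyle\sum_a|\db\pi_a|^2_k\,dm\le0 .
\]
If $\V$ is parallel, the lemma applied to $-f-p(r-1)u_k$ gives $\deg\V\ge p\mu(E)$. This proves the first claim.

Let $k'$ be another tame solution. Then $u(k,k')\le u_k+(r-1)u_{k'}$ and $\Delta u(k,k')=Q(k,k')$. Applying the lemma to the difference of the two sides shows that $Q(k,k')=0$. So $q(k,k')$ is parallel for $k$, and so is its top eigenspace. If $k$ is irreducible, $q(k,k')$ is scalar, and $k=k'$ by normalization.
\end{proof}

\subsection{The distribution of approximate solutions}
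From now on, $E$ is $m$-stable, and $C$ denotes various constants. For $j\ge1$, let $h_j$ be the normalized metric conformal to $h^{1/j}$, and put $e_j=|K^\circ_{h_j}|$. By Theorems \ref{thm:pert} and \ref{thm:hn},
\[
e_j\le C,\qquad\int e_j\,dm\to0 .
\]
Integrating \eqref{eq:idu} gives $\int Q(h_0,h_j)\,dm\le C$. We write $\av_N$ for the average over $1\le j\le N$.

Let $\QQ\to M$ be the bundle of nonnegative $h_0$-self-adjoint endomorphisms of trace one. It is compact, and $q_j=q(h_0,h_j)$ is a section of it. For $q\in\QQ_x$ and a metric $k$ on $E_x$, put
\[
q^k=\frac{q\,h_0^{-1}k}{\tr(q\,h_0^{-1}k)} .
\]
This is nonnegative and $k$-self-adjoint, it has the same image as $q$, and $q_j^k=q(k,h_j)$.

By Koml\'os' theorem \cite{Ko}, a bounded sequence in $L^1$ has a subsequence all of whose subsequences are Ces\`aro convergent almost everywhere, to a finite limit. We apply it to $\Phi(q_j)$, for $\Phi$ in a countable dense subset of $C(\QQ)$, and to the integrals of $Q(h_0,h_j)$ over the plaques, viewed as functions on the transversals. After passing to a diagonal subsequence, we may assume:
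\begin{itemize}
\item For almost every $x$, the measures $\av_N\delta_{q_j(x)}$ converge weakly to a probability measure $\nu_x$ on $\QQ_x$.
\item For every plaque $P$ of almost every leaf,
\begin{equation}\label{eq:plaque}
\sup_N\ \av_N\int_PQ(h_0,h_j)<\infty .
\end{equation}
\end{itemize}

We now need some linear algebra. View $\Lambda^vE$ as the image of the antisymmetrization $\mathsf A$ of $E^{\otimes v}$, and put $q^1\wedge\dots\wedge q^v=\mathsf A(q^1\otimes\dots\otimes q^v)\mathsf A$. For $q^i\in\QQ_x$, this operator is nonnegative, with trace at most one. Expanding $(\sum_iq^i)^{\wedge v}$ shows that $\dim\sum_i\im q^i\ge v$ if and only if some wedge of $v$ of the $q^i$, with repetitions allowed, is nonzero.

Given a probability measure $\nu$ on $\QQ_x$ and a subspace $V\subset E_x$, put
\[
\nu[V]=\nu\{q\mid\im q\subset V\},\qquad\delta(V)=\nu[V]-\frac{\dim V}r .
\]
The function $\delta$ is upper semicontinuous, so it attains its maximum. We call its minimal nonzero maximizers the \emph{blocks} of $\nu$. They exist, since $\delta(0)=\delta(E_x)=0$. On the normalized inner products of $E_x$, we define
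\[
\varphi_\nu(k)=\int\log\tr(q\,h_0^{-1}k)\,d\nu(q).
\]
The minimum of this function is a version of Tyler's estimator \cite{Ty}.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item The blocks are linearly independent. If $V$ is a block of dimension $v$, then with positive probability $v$ independent samples of $\nu$ have images in $V$ and a nonzero wedge.
\item The function $\varphi_\nu$ is convex and $1$-Lipschitz. If $E_x$ is a block, then $\varphi_\nu$ is proper and has a unique minimum $k$, characterized by $\int q^kd\nu=\id/r$. The least eigenvalue $\gamma$ of its Hessian at $k$ is positive, and
\begin{equation}\label{eq:coercive}
\varphi_\nu(k')-\varphi_\nu(k)\ge\tfrac\gamma2\big(d(k,k')-\tfrac12\big).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\delta(V+V')+\delta(V\cap V')\ge\delta(V)+\delta(V')$, so maximizers are closed under sums and intersections. Hence distinct blocks intersect in $0$, and if $\max\delta>0$ there is only one block. Suppose $\max\delta=0$, let $U$ be a direct sum of blocks, and let $V$ be a further block. Then $V\cap U$ is $0$ or $V$. In the second case, since $\im q\ne0$, we would have $\nu[U]\ge(\dim U+\dim V)/r$, which is impossible. This proves independence.

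By maximality, a proper subspace $V'$ of a block $V$ has $\nu[V']<\nu[V]$. So the integral $\bar q$ of $q$ over $\{\im q\subset V\}$ has image $V$. The expectation of the wedge of $v$ samples, over the event that their images lie in $V$, equals $\bar q^{\wedge v}\ne0$. This proves (i).

For (ii), consider a geodesic $k_t=ke^{tB}$, with $B$ trace-free, $k$-self-adjoint and of norm one. Let $\beta_1<\dots<\beta_l$ be the eigenvalues of $B$, and $\Pi_i$ its spectral projections. Then
\[
\varphi_\nu(k_t)-\varphi_\nu(k)=\int\log\tr(q^ke^{tB})\,d\nu .
\]
The first and second derivatives of the integrand are the mean and the variance of the $\beta_i$, for probabilities $p_i(t)$ proportional to $e^{t\beta_i}\tr(q^k\Pi_i)$. This gives convexity, the Lipschitz bound, and the equation for critical points. It also shows that the Hessian at $k$ is
\begin{equation}\label{eq:hessian}
B\mapsto\int\big(\tr(q^kB^2)-\tr(q^kB)^2\big)\,d\nu .
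\end{equation}
If $E_x$ is a block, then $\delta(V)<0$ for all proper nonzero $V$. Let $U_i$ be the sum of the first $i$ eigenspaces of $B$. The slope of $\varphi_\nu(k_t)$ at $t=+\infty$ is
\[
\beta_l-\sum_{i<l}(\beta_{i+1}-\beta_i)\nu[U_i]>\beta_l-\sum_{i<l}(\beta_{i+1}-\beta_i)\frac{\dim U_i}r=\frac{\tr B}r=0 .
\]
Hence $\varphi_\nu$ is proper. If the second derivative vanished at one point of a geodesic, it would vanish on all of it, contradicting properness. So the minimum is unique and nondegenerate. Finally, for $t\ge0$ we have $p_i(t)\ge e^{-2t}p_i(0)$. On geodesics starting at the minimum, the second derivative is therefore at least $\gamma e^{-2t}$. Integrating twice gives \eqref{eq:coercive}.
\end{proof}

\subsection{The system of blocks}
\begin{proposition}\label{prop:system}
The blocks of the measures $\nu_x$ form a system $\V$ with $\mu(\V)\ge\mu(E)$. Consequently, $E_x$ is the only block of $\nu_x$ for almost every $x$.
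\end{proposition}

The proof rests on a unique continuation property, which comes from the following standard dichotomy.

\begin{lemma}\label{lem:dichotomy}
Let $f_i\le0$ be smooth functions on a plaque $P$, with $\Delta f_i\ge-g_i$, where $g_i\ge0$ is bounded in $L^1(P)$. Then a subsequence either converges in $L^1_\loc(P)$, or tends to $-\infty$ in measure.
\end{lemma}
\begin{proof}
The Green potentials $v_i\ge0$, defined by $-\Delta v_i=g_i$ with zero boundary values, are precompact in $L^1(P)$. The functions $f_i-v_i$ are subharmonic and nonpositive. So a subsequence of them converges in $L^1_\loc$ or tends to $-\infty$ locally uniformly.
\end{proof}

For $J=(j_1,\dots,j_v)$, let $w_J$ be the quotient metric on $\Lambda^vE$ induced by $h_{j_1}\otimes\dots\otimes h_{j_v}$ through $\mathsf A$. For a normalized regular metric $h$, let $\Lambda^vh$ be the restriction of $h^{\otimes v}$. Then
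\[
w_J^{-1}\Lambda^vh=(h_{j_1}^{-1}h)\wedge\dots\wedge(h_{j_v}^{-1}h).
\]
Passing to a quotient does not decrease the least eigenvalue of the mean curvature, so \eqref{eq:idu} gives
\begin{equation}\label{eq:wedge}
\Delta u(\Lambda^vh,w_J)\ge Q(\Lambda^vh,w_J)-v|K_h^\circ|-(e_{j_1}+\dots+e_{j_v}).
\end{equation}

Fix a leaf $L$ on which \eqref{eq:plaque} holds and $\nu_x$ is defined almost everywhere. Let $Y$ be the Polish space of measurable sections of $\QQ|_L$, with the $L^1_\loc$-topology. Call $q\in Y$ a \emph{limit section} if it is the limit of a sequence of sections $q_j|_L$ along which $\int_PQ(h_0,h_j)$ is bounded for each plaque $P\subset L$.

\begin{lemma}\label{lem:uc}
If $q^1,\dots,q^v$ are limit sections, not necessarily distinct, then their wedge either vanishes almost everywhere on $L$ or is nonzero almost everywhere on $L$. Hence the span of the images of finitely many limit sections has almost everywhere constant dimension.
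\end{lemma}
\begin{proof}
The approximating functions
\[
f_J=\log\tr(q_{j_1}\wedge\dots\wedge q_{j_v})=u(\Lambda^vh_0,w_J)-\textstyle\sum_iu(h_0,h_{j_i})
\]
are nonpositive. By \eqref{eq:wedge} and \eqref{eq:idu}, they satisfy $\Delta f_J\ge-C-\sum_iQ(h_0,h_{j_i})$. Lemma \ref{lem:dichotomy} gives the claim on each plaque, and $L$ is connected.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
The blocks depend measurably on $x$, because $\nu_x$ does. We proceed in three steps.

\emph{Step 1: Sampling on a leaf.} By \eqref{eq:plaque}, Markov's inequality and Rellich's theorem on plaques, the measures $\av_N\delta_{q_j|_L}$ on $Y$ are tight. Indeed, up to an arbitrarily small mass they are all carried by a compact set of the form
\[
\text{closure of }\big\{q_j|_L\ \big|\ \textstyle\int_PQ(h_0,h_j)\le C_P\text{ for all }P\subset L\big\}.
\]
Let $\nu^L$ be any weak limit point. It is carried by limit sections. Testing against the continuous functions $q\mapsto\int_P\Phi(q(x))$, for $\Phi\in C(\QQ)$, shows that $q(x)$ has law $\nu_x$ for almost every $x\in L$.

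\emph{Step 2: The blocks can be labelled along $L$.} Take independent samples $q^1,q^2,\dots$ of $\nu^L$. For a finite set of indices $I$, put $V_I(x)=\sum_{i\in I}\im q^i(x)$. For almost every $x$, the following hold almost surely.
\begin{itemize}
\item For each $I$, the number $\nu_x[V_I(x)]$ is the asymptotic frequency of the indices $i$ with $\dim V_{I\cup\{i\}}(x)=\dim V_I(x)$. This is the law of large numbers.
\item Every block of $\nu_x$ is one of the spaces $V_I(x)$. This follows from Lemma \ref{lem:blocks}(i).
\end{itemize}
By Fubini's theorem, we can fix one sequence of limit sections for which both statements hold at almost every $x$. By Lemma \ref{lem:uc}, the dimensions of the $V_I(x)$ are almost everywhere independent of $x$. Hence so are the inclusions between these spaces and the values of $\delta$ on them. These data determine which $V_I(x)$ are blocks. So there are sets $I_1,\dots,I_l$ such that the blocks at almost every $x\in L$ are $V_a(x):=V_{I_a}(x)$.

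Let $v_a=\dim V_a$, and let $c_a(x)>0$ be the probability in Lemma \ref{lem:blocks}(i). Consider the condition on $v_a$ limit sections that their images lie in $V_a(x)$ and their wedge is nonzero. By Lemma \ref{lem:uc}, it holds at almost every $x$ or fails at almost every $x$. Let $\mathcal E_a\subset Y^{v_a}$ be the event that it holds. By Fubini's theorem, $c_a(x)$ is almost everywhere equal to the probability of $\mathcal E_a$, for every choice of the limit point $\nu^L$. Thus $\min_ac_a(x)$ is constant along the leaves, and by ergodicity it is a constant $c>0$.

\emph{Step 3: The blocks are holomorphic.} Fix a normalized regular metric $h$, and let $\Theta_N^v$ be the average of $Q(\Lambda^vh,w_J)$ over $J\in\{1,\dots,N\}^v$. Integrating \eqref{eq:wedge} gives
\begin{equation}\label{eq:theta}
\limsup_N\int\Theta_N^v\,dm\le v\int|K_h^\circ|\,dm .
\end{equation}
Let $P\subset L$ be a plaque of the $i$-th chart, put $\chi=\chi_i\rho_i$, and fix $a$ and $v=v_a$. By Fatou's lemma, $\liminf_N\int_P\chi\Theta_N^v$ is finite for almost every $P$. Choose a subsequence which realizes this lower limit, and along which the measures of Step 1 converge. By Skorokhod's theorem, we can realize the uniformly distributed tuples $(q_{j_1},\dots,q_{j_v})$ on one probability space, so that they converge almost surely in $Y^v$.

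On the event $\mathcal E_a$, the endomorphisms $q_J=q(\Lambda^vh,w_J)$ then converge in measure on $P$ to the orthogonal projection $\Pi$ onto the line $\Lambda^vV_a$. Write $\db q_J=q_J^{1/2}Z_J$, so that $|Z_J|^2=Q(\Lambda^vh,w_J)$. If $\int_P\chi|Z_J|^2$ is bounded along a subsequence, a weak limit $Z$ satisfies $\db\Pi=\Pi Z$ on $\{\chi>0\}$. In that case $\Pi$ is weakly holomorphic there, and $\int_P\chi|\db\Pi|^2\le\liminf\int_P\chi|Z_J|^2$.

By Fatou's lemma, the last lower limit is almost surely finite, and $\mathcal E_a$ has probability at least $c$. Since the Pl\"ucker embedding is a holomorphic isometry, the $h$-orthogonal projection $\pi_a$ onto $V_a$ is weakly holomorphic as well, and
\[
c\int_P\chi|\db\pi_a|_h^2\le\liminf_N\int_P\chi\,\Theta_N^v .
\]
By (W), the $V_a$ are saturated coherent subsheaves on $L$, so they form a system $\V$. Now sum over $a$, integrate over the transversals, and use Fatou's lemma with \eqref{eq:theta}. We get
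\[
\int\textstyle\sum_a|\db\pi_a|_h^2\,dm\le C\displaystyle\int|K_h^\circ|\,dm,
\]
with $C$ independent of $h$. By \eqref{eq:cw}, it follows that $\deg\V-\mu(E)\rank\V\ge-C\int|K_h^\circ|\,dm$. Taking $h=h_j$ and $j\to\infty$ yields $\mu(\V)\ge\mu(E)$. As $E$ is $m$-stable, $\V$ is trivial.
\end{proof}

\subsection{The barycentre}
By Proposition \ref{prop:system} and Lemma \ref{lem:blocks}, the function $\varphi=\varphi_{\nu_x}$ has a unique minimum $k(x)$ for almost every $x$. The lemma also applies to the measures $\av_N\delta_{q_j(x)}$, since each $q_j$ is invertible. They give functions
\[
\varphi_N(k')=\av_N\big(u(k',h_j)-u(h_0,h_j)\big),
\]
whose minima $k_N$ are regular metrics, by the implicit function theorem. In almost every fibre, $\varphi_N\to\varphi$ locally uniformly with all derivatives. Hence $k_N\to k$ almost everywhere.

\begin{proposition}\label{prop:barycentre}
The metric $k$ is a tame solution.
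\end{proposition}

The main point is that the unknown curvature of $k_N$ drops out of \eqref{eq:idu}. For a normalized metric $k'$, put
\[
\psi_N(k')=\varphi_N(k')-\varphi_N(k_N)\ge0,\qquad\eta_N=\av_N\big(2e_j+Q(k_N,h_j)\big).
\]

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item $\eta_N\to0$ in $L^1(m)$, and every smooth normalized metric $k'$ on an open subset of a leaf satisfies
\begin{equation}\label{eq:psi}
\Delta\psi_N(k')\ge\av_NQ(k',h_j)-|K_{k'}^\circ|-\eta_N .
\end{equation}
\item The function $f=-\varphi(k)\ge0$ satisfies $d(h_0,k)\le C(1+f)$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\av_Nq(k_N,h_j)=\id/r$ and $K_{k_N}^\circ$ is trace-free, equation \eqref{eq:idu} gives
\begin{equation}\label{eq:balanced}
\Delta\av_Nu(k_N,h_j)=\av_N\big(\tr(q(k_N,h_j)K_{h_j}^\circ)+Q(k_N,h_j)\big).
\end{equation}
Integrating, we get $\int\av_NQ(k_N,h_j)\,dm\le\av_N\int e_j\,dm\to0$. Subtracting \eqref{eq:balanced} from the average of \eqref{eq:idu} for $k'$ gives \eqref{eq:psi}.

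Let $\gamma_N$ be the least eigenvalue of the Hessian of $\varphi_N$ at $k_N$. By \eqref{eq:hessian}, this Hessian is the average of a fixed polynomial in $q(k_N,h_j)$. Differentiating in a unitary frame which is parallel along a curve, we see that
\[
|\nabla\gamma_N|^2\le C\av_N|\nabla^{k_N}q(k_N,h_j)|^2\le C\eta_N .
\]
The functions $\gamma_N$ are bounded, and converge almost everywhere to the corresponding eigenvalue $\gamma>0$ for $\varphi$. So $\gamma$ is constant along the leaves, hence constant. Now (ii) is \eqref{eq:coercive} for $k'=h_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barycentre}]
Restrict $N$ to a subsequence such that $\eta_N\to0$ in $L^1(P)$ for almost every plaque $P$. Fix such a plaque, on which also \eqref{eq:plaque} holds and the convergences above hold almost everywhere.

\emph{Step 1: $k$ is locally bounded.} Put $f_N=\psi_N(h_0)=-\varphi_N(k_N)$, so that $f_N\to f$ almost everywhere. By \eqref{eq:psi}, \eqref{eq:idu} and \eqref{eq:balanced},
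\begin{equation}\label{eq:fN}
-C-\eta_N\le\Delta f_N\le C+\av_NQ(h_0,h_j).
\end{equation}
By \eqref{eq:plaque}, Lemma \ref{lem:dichotomy} applies to $-f_N$. As $f$ is finite, we conclude that $f_N\to f$ in $L^1_\loc(P)$. Then $\Delta f\ge-C$, so $f$ is locally bounded above. By Lemma \ref{lem:psi}(ii), $d(h_0,k)$ is locally bounded.

\emph{Step 2: $k$ is a solution.} Fix a ball $B'\Subset P$, and choose $R$ with $d(h_0,k)\le R$ almost everywhere on $B'$. Write $k_N=h_0e^{s_N}$ and put $b_N=h_0\exp(\zeta(|s_N|)s_N)$, where $\zeta$ is a compactly supported smooth function equal to one on $[0,R+1]$. These metrics are smooth, normalized and uniformly bounded, and $b_N\to k$ almost everywhere on $B'$. Therefore
\[
\psi_N(b_N)=\varphi_N(b_N)+f_N\to0\quad\text{in }L^1(B').
\]
By Fubini's theorem, there are a subsequence and a smaller concentric ball $B$ such that $\psi_N(b_N)\to0$ in $L^1(\partial B)$.

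Using (D) with $\eps=0$, followed by a conformal change, we find normalized metrics $k_N'$ on $\overline B$ with $K^\circ_{k_N'}=0$ and boundary values $b_N$. Since $\Delta u(k_N',h_0)\ge-C$, they are uniformly bounded, by the maximum principle. By (R), a subsequence converges locally smoothly on $B$ to a normalized metric $k'$ with $K_{k'}^\circ=0$.

By \eqref{eq:psi} we have $\Delta\psi_N(k_N')\ge-\eta_N$. Apply Green's formula to $\psi_N(k_N')$ and the solution of $-\Delta w=1$, $w|_{\partial B}=0$. This gives
\[
0\le\int_B\psi_N(k_N')\le C\int_{\partial B}\psi_N(b_N)+C\int_B\eta_N\longrightarrow0 .
\]
On the other hand, $\psi_N(k_N')\to\varphi(k')-\varphi(k)$ almost everywhere. By uniqueness of the minimum, $k=k'$ almost everywhere on $B$. As $B'$ can be centred at any point, $k$ is a solution.

\emph{Step 3: $k$ is tame.} We first show that $f$ is smooth on $P$. We have $\psi_N(k)=\varphi_N(k)+f_N\to0$ in $L^1_\loc(P)$, so \eqref{eq:psi} for $k'=k$ implies that $\av_N|\nabla^kq_j^k|^2\to0$ in $L^1_\loc(P)$. For a smooth function $\Phi$ on the bundle over $P$ of nonnegative $k$-self-adjoint endomorphisms of trace one, put $\langle\Phi\rangle(x)=\int\Phi(q^k)\,d\nu_x$. Differentiate $\av_N\Phi(q_j^k)$ along a vector field $X$ and let $N\to\infty$. We get $X\langle\Phi\rangle=\langle\tilde X\Phi\rangle$ in the sense of distributions, where $\tilde X$ is the $\nabla^k$-horizontal lift of $X$. By iteration, all derivatives of $\langle\Phi\rangle$ are locally bounded, so it is smooth. This applies to $f$, which is $\langle\Phi\rangle$ for $\Phi(p)=\log\tr(p\,k^{-1}h_0)$.

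By \eqref{eq:fN}, the functions $\Delta f_N+C+\eta_N$ are nonnegative, and their integrals against $m$ tend to $C$. On almost every plaque, they converge as distributions to $\Delta f+C$. Testing against $\chi_i\rho_i$ and using Fatou's lemma on the transversals, we find that $\Delta f$ is $m$-integrable, with $\int\Delta f\,dm\le0$. Finally, by Lemma \ref{lem:psi}(ii) there is a constant $C_1>0$ such that $u_k-C_1f$ is bounded above. Lemma \ref{lem:stokes} now gives $\int\Delta u_k\,dm\le C_1\int\Delta f\,dm\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hk}]
If $E$ is $m$-stable, Proposition \ref{prop:barycentre} provides a tame solution. By Proposition \ref{prop:easy}, a tame solution is irreducible if and only if $E$ is $m$-stable, and it is then unique.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Stable bundles without continuous solutions}
Let $\Sigma$ be a closed hyperbolic surface with fundamental group $\Gamma$. Let $\Gamma$ act on the torus $\mathbb T^2$ through a surjection onto a non-abelian free subgroup of $\mathrm{SL}_2(\Z)$. Consider the suspension $M=(\mathbb H^2\times\mathbb T^2)/\Gamma$, whose leaves cover $\Sigma$. The normalized product $m$ of the area and the Haar measure is harmonic and ergodic, and it has full support. Let $(E,h_0,\nabla)$ be the flat bundle of a homomorphism $\Gamma\to\mathrm{SU}(2)$ with dense image. Any smooth leafwise $(0,1)$-form $\alpha$ with values in $\End E$ defines a holomorphic structure $\db+\alpha$.

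\begin{proposition}
If $\|\alpha\|_{L^2(m)}+\|\nabla\alpha\|_{L^1(m)}$ is small enough, then $(E,\db+\alpha)$ is $m$-stable. Among these bundles there are some whose tame solution is not continuous, and which have no continuous solution at all.
\end{proposition}
\begin{proof}
Let $W$ be the space of trace-free symmetric $3\times3$ matrices, on which $\mathrm{SU}(2)$ acts through $\mathrm{SO}(3)$. The representation of $\Gamma$ on $L^2(\mathbb T^2;W)$ has no almost invariant vectors. On the constants, this follows from density. On their complement, taking norms of Fourier coefficients would give almost invariant vectors in $\ell^2(\Z^2\setminus0)$. This is impossible, because a non-abelian free group acts on $\Z^2\setminus0$ with amenable stabilizers. By Poincar\'e's inequality on large discs in $\mathbb H^2$, there is then $c>0$ such that $\|\nabla S\|_{L^2(m)}\ge c\|S\|_{L^2(m)}$ for all sections $S$ of the associated flat bundle on $M$ with fibre $W$.

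A nontrivial system consists of one or two lines. Let $n_a$ be the unit vector in $i\,\mathfrak{su}(E)$ in the direction of $\pi_a-\frac12$, and put $S=\sum_a(n_a\otimes n_a-\frac13\id)$. A vector orthogonal to all $n_a$ is an eigenvector of $S$ with eigenvalue $-\frac13$ or $-\frac23$, so $|S|\ge\frac13$. Hence $\int\sum_a|\db\pi_a|^2dm\ge c_1^2$, for some $c_1>0$ independent of the system. For small $\alpha$, equation \eqref{eq:cw} for $\db+\alpha$ gives
\[
\deg\V-\mu(E)\rank\V\le C\big(\|\nabla\alpha\|_{L^1}+\|\alpha\|_{L^2}^2\big)-\big(c_1-C\|\alpha\|_{L^2}\big)^2<0 .
\]

The origin of $\mathbb T^2$ gives a compact leaf $\Sigma$, a neighbourhood of which is identified with a neighbourhood of the zero section in a flat plane bundle. Choose $\alpha_0$ on $\Sigma$ such that $(E|_\Sigma,\db+\alpha_0)$ is not semistable. Put $\alpha=\zeta(|t|/\delta)\alpha_0$, where $|t|$ is a smooth Euclidean norm on the plane bundle, and $\zeta$ is a cutoff function equal to one near zero. By linearity of the holonomy, $\alpha$ and $\nabla\alpha$ are bounded uniformly in $\delta$, and their support has measure $O(\delta^2)$. So the bundle is $m$-stable for small $\delta$. Since $m$ has full support, (R) shows that a continuous solution would be a smooth solution on every leaf. This is impossible on $\Sigma$.
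\end{proof}

\subsection{The trace of the curvature}
Foliate $\mathbb T^3$ by dense parallel planes whose normal direction is very well approximated by rational ones. More precisely, assume there are $\xi_j\in\Z^3$, with $|\xi_j|$ strictly increasing, whose projections $\xi_j'$ onto the planes satisfy $0<|\xi_j'|\le|\xi_j|^{-j}$. The function
\[
g(x)=\sum_j|\xi_j'|^2\cos2\pi\langle\xi_j,x\rangle
\]
is the leafwise divergence of a smooth leafwise vector field. It is therefore the mean curvature $K_0$ of a smooth leafwise unitary connection on the trivial line bundle.

Suppose $e^wh_0$ has constant mean curvature, with $w$ integrable. The constant must be zero, so $\Delta w=g$. The Fourier coefficients of $w$ at the frequencies $\xi_j$ then all have the same nonzero modulus, which contradicts the Riemann--Lebesgue lemma. So the trace of $K_h$ cannot be prescribed in Theorem \ref{thm:hk}, even in rank one.

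\appendix
\section{Related generalizations}

\subsubsection*{Transverse correspondences}
Baraglia and Hekmati \cite{BH} prove a Hitchin--Kobayashi correspondence for foliations which are complex in the \emph{transverse} directions; see also \cite{GKO}. There the metric is constant along the leaves and the equation is transversely elliptic. Here it is elliptic along the leaves and contains no transverse derivatives, so neither result implies the other.

\subsubsection*{Stability along the leaves}
Koziarz and Maubon \cite{KM} define degrees along a holomorphic foliation by curves with an invariant transverse measure. They show that harmonic Higgs bundles are semistable, and weakly polystable, along the leaves. This is the analogue of Proposition \ref{prop:easy}. We are not aware of an earlier existence result in the opposite direction.

\subsubsection*{A single leaf}
For a compact complex manifold, Theorems \ref{thm:hn} and \ref{thm:minimax} are contained in the work of Li, Zhang and Zhang \cite{LZZ}, which extends \cite{AB} and results of several other authors. Their proof uses the Rellich--Kondrachov theorem and the solvability of the Poisson equation, neither of which is available here. The correspondences on noncompact manifolds in \cite{Si,Mo,ZZZ} assume finite volume or impose decay of the curvature, and do not apply to the leaves of a general foliation.

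\subsubsection*{Line bundles and harmonic maps}
For line bundles, Theorem \ref{thm:minimax} is the Hahn--Banach duality between positivity and harmonic measures, in the style of Sullivan \cite{Su} and Ghys \cite{Gh}. Leafwise variational problems go back to Gromov \cite{Gro}. Corlette and Zimmer \cite{CZ} construct measurable leafwise harmonic maps for cocycles. The idea of recording degeneration by probability measures on a compactification, and of extracting from them either a reduction or a barycentre, comes from that circle of ideas. In our setting there is no flat connection to compare the fibres, and Lemmas \ref{lem:uc} and \ref{lem:psi} make up for its absence.

\section{Further research}
\begin{enumerate}
\item Which additional condition makes the tame solution continuous? By Section \ref{sec:examples}, stability for one harmonic measure of full support is not enough.
\item Does Theorem \ref{thm:hk} extend to leafwise Higgs bundles, and to regular Lie algebroids with arbitrary compact isotropy?
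\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{AB} M.~F.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).
\bibitem{BS} S.~Bando and Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and analysis on complex manifolds, World Scientific, 1994.
\bibitem{BH} D.~Baraglia and P.~Hekmati, \emph{A foliated Hitchin--Kobayashi correspondence}, arXiv:1802.09699.
\bibitem{Ca} A.~Candel, \emph{The harmonic measures of Lucy Garnett}, Adv. Math. 176 (2003).
\bibitem{CZ} K.~Corlette and R.~J.~Zimmer, \emph{Superrigidity for cocycles and hyperbolic geometry}, Internat. J. Math. 5 (1994).
\bibitem{CP} M.~G.~Crandall and A.~Pazy, \emph{Semi-groups of nonlinear contractions and dissipative sets}, J. Funct. Anal. 3 (1969).
\bibitem{Do85} S.~K.~Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
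\bibitem{Do92} S.~K.~Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992).
\bibitem{Ga} L.~Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983).
\bibitem{Gh} \'E.~Ghys, \emph{Laminations par surfaces de Riemann}, Panor. Synth\`eses 8 (1999).
\bibitem{GKO} L.~H.~S.~Gomes, H.~Kasuya and T.~Ono, \emph{Kobayashi--Hitchin correspondence on equivariant and basic bundles}, arXiv:2611.18283.
\bibitem{Gr} \v Z.~Grad, \emph{Fundamentals of Lie categories and Yang--Mills theory for multiplicative Ehresmann connections}, PhD thesis, Universidade de Lisboa, 2025, arXiv:2507.08220.
\bibitem{Gro} M.~Gromov, \emph{Foliated Plateau problem I, II}, Geom. Funct. Anal. 1 (1991).
\bibitem{JW} A.~Jacob and T.~Walpuski, \emph{Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, arXiv:1603.07702.
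\bibitem{Ko} J.~Koml\'os, \emph{A generalization of a problem of Steinhaus}, Acta Math. Acad. Sci. Hungar. 18 (1967).
\bibitem{KM} V.~Koziarz and J.~Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. 185 (2017).
\bibitem{LZZ} C.~Li, C.~Zhang and X.~Zhang, \emph{Mean curvature positivity and rational connectedness}, arXiv:2112.00488.
\bibitem{Mo} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for analytically stable bundles}, arXiv:1712.08978.
\bibitem{NS} M.~S.~Narasimhan and C.~S.~Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).
\bibitem{Po} D.~Popovici, \emph{A simple proof of a theorem by Uhlenbeck and Yau}, Math. Z. 250 (2005).
\bibitem{Si} C.~T.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
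\bibitem{Su} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem{Ty} D.~E.~Tyler, \emph{A distribution-free $M$-estimator of multivariate scatter}, Ann. Statist. 15 (1987).
\bibitem{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{ZZZ} C.~Zhang, P.~Zhang and X.~Zhang, \emph{Higgs bundles over non-compact Gauduchon manifolds}, arXiv:1804.08994.
\end{thebibliography}

\end{document}
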